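\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rk}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Std}{\mathrm{Std}}
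\newcommand{\prim}{\mathrm{prim}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The optimal spectral large sieve for spinor coefficients on $\GSp(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Hecke--Maaß cusp forms on $\GSp(4)$ with tempered spectral parameters $|\mu_1|\le T_1$, $|\mu_2|\le T_2$, where $1\le T_1\le T_2$. We prove that the coefficients of their spinor $L$-functions satisfy a large sieve inequality with constant $(T_1^2T_2^4+T_2^2N)(T_2N)^\eps$, for sums of every length $N$. The first term is the Plancherel volume of the family, and the second is attained by Yoshida lifts. We also obtain the Lindelöf hypothesis on average for the fourth moment of the spinor $L$-functions and, when $T_1\asymp T_2$, for the second moment of the standard $L$-functions. All results are unconditional.
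\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Families and the large sieve}

Many statements that cannot be proved for one automorphic form become accessible on average over a family. The large sieve is among the most flexible tools for this purpose. It measures how close the coefficients of the forms are to being orthogonal, and it applies to arbitrary linear combinations of them.

For Maaß forms on $\SL(2,\Z)$ with spectral parameter at most $T$ and sums of length $N$, the large sieve constant is essentially $T^2+N$ \cite{di}. In higher rank the analogous bound can fail. For $\SL(3,\Z)$, Blomer and Buttcane \cite{bb} obtained $T^5+T^2N$ and showed that Eisenstein series force the second term. Young \cite{young} then improved the estimate for long sums when only cusp forms in a unit window are kept. There are also inequalities for general families on $\GL(n)$ \cite{dk,tz,pt}, designed for sums that are very long compared with the conductor.

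For $\GSp(4)$, Comtat, Lesesvre and Man \cite{clm} made the Kuznetsov formula effective in the spectral aspect. Let $A_\varpi(k,m)$ be the Fourier coefficients of a Hecke--Maaß cusp form $\varpi$, so that the $A_\varpi(1,n)$ are the coefficients of its spinor $L$-function. For $T_1$ large and $T_2\ge 3T_1$, their Theorem~1.3 gives
\begin{equation}\label{eq:clm}
\sum_{\substack{T_1\le|\mu_1|\le2T_1\\T_2\le|\mu_2|\le2T_2}}\Big|\sum_{n\le N}\alpha(n)A_\varpi(1,n)\Big|^2
\ll\big(T_1^2T_2^4+N^{5/3}T_1T_2^{5/3}+N^3T_1T_2^{7/4}\big)(T_2N)^\eps\|\alpha\|_2^2 .
\end{equation}
The aim of this paper is to replace the bracket by $T_1^2T_2^4+T_2^2N$ for all $N$, and to show that the term $T_2^2N$ is necessary even for cusp forms.

\subsection{Main technical results}

As in the proof of the Kuznetsov formula, we compare the norm of a Poincaré series with its projection to the cusp forms. Our series is not spherical, and we do not expand its norm into Kloosterman sums. Two estimates are needed.

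\subsubsection{The spectral transform}

Theorem~\ref{thm:spec} provides a single test function which detects the whole family with the correct weight. Its support is very thin in the lower triangular directions, at scales adapted separately to $T_1$ and $T_2$. The construction is in the spirit of the analytic newvectors of Jana and Nelson \cite{jn}. Its proof uses only four first-order differential operators.

\subsubsection{The arithmetic side}

The Poincaré series becomes a sum over the primitive vectors of a symplectic lattice in a box with sides $R,R,R/T_2,R/T_2$, where $R=N^{1/2}/(T_1T_2)$. Theorem~\ref{thm:arith} shows that its square norm exceeds the diagonal term by a factor of essentially at most $1+R^2$, as long as $R\le T_2^2$. Bounding such norms by counting overlaps is a classical idea, see for instance \cite{br}, but counting alone is not enough here. We use two kinds of cancellation. Vectors in a common Lagrangian plane give almost orthogonal contributions. For other pairs of vectors, we split the lattice into two planes and average over all ways of gluing them back, which produces a finite Radon transform.

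The limit $R=T_2^2$ corresponds to $N=T_1^2T_2^6$. This is the square root of the conductor of the Rankin--Selberg convolution of two typical members of the family. All longer sums can therefore be treated by duality and the functional equation. In that last step we follow the strategy of Duke and Kowalski \cite{dk} as refined by Young \cite{young}.

\subsection{Consequences}

For $1\le T_1\le T_2$, let $\cF=\cF(T_1,T_2)$ be the set of Hecke--Maaß cusp forms whose spectral parameters, ordered so that $|\mu_1|\le|\mu_2|$, satisfy
\[
\mu_1,\mu_2\in i\R,\qquad |\mu_1|\le T_1,\qquad|\mu_2|\le T_2 .
\]
By unitarity, every form in \eqref{eq:clm} belongs to $\cF(2T_1,2T_2)$. We assume nothing about temperedness at the finite places.

\subsubsection{Large sieve inequalities}

The following is our main result.

\begin{thm}[Large sieve]\label{thm:main}
For all $1\le T_1\le T_2$, all $N\ge1$ and all complex sequences $\alpha$,
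\[
\sum_{\varpi\in\cF}\Big|\sum_{n\le N}\alpha(n)A_\varpi(1,n)\Big|^2\ll_\eps\big(T_1^2T_2^4+T_2^2N\big)(T_2N)^\eps\|\alpha\|_2^2 .
\]
\end{thm}

\begin{thm}[Optimality]\label{thm:lower}
There is an absolute constant $T_0$ such that, for $T_0\le T_1\le T_2$ and $N\ge1$, some nonzero sequence $\alpha$ satisfies
\[
\sum_{\varpi\in\cF}\Big|\sum_{n\le N}\alpha(n)A_\varpi(1,n)\Big|^2\gg\Big(|\cF|+\frac{T_2^2N}{\log 2N}\Big)\|\alpha\|_2^2 .
\]
\end{thm}

\begin{rk}
Thus Theorem~\ref{thm:main} is sharp, up to $(T_2N)^\eps$, for every $N\ge(T_1T_2)^2$. For smaller $N$ it gives the Plancherel volume $T_1^2T_2^4$ of the family. When $T_1\asymp T_2\asymp T$, we have $|\cF|\asymp T^6$ by the Weyl law \cite{fm} and \cite[Proposition~2.1]{clm}, so the theorem is sharp for all $N$. In that case the bound $T^{6+\eps}$ holds up to $N=T^4$, whereas \eqref{eq:clm} gives it up to $N=T^{13/12}$.
\end{rk}

The easier part of the argument applies to all Fourier coefficients at once.

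\begin{thm}[Large sieve in two indices]\label{thm:two}
For all $1\le T_1\le T_2$ and $N\ge1$,
\[
\sum_{\varpi\in\cF}\Big|\sum_{k^2m\le N}\alpha(k,m)A_\varpi(k,m)\Big|^2\ll_\eps\Big(T_1^2T_2^4+T_2^2N+\frac{N^2}{T_1^2T_2^2}\Big)(T_2N)^\eps\|\alpha\|_2^2 .
\]
\end{thm}

\begin{rk}
For the standard coefficients $A_\varpi(k,1)$ with $k\le K$, this gives the constant $T_1^2T_2^{4+\eps}$ whenever $K\le T_1T_2$. This contains the whole range in which the second inequality of \cite[Theorem~1.3]{clm} improves on the trivial bound. For $T_1=T_2$ it cannot be extended by any power, see Remark~\ref{rk:std}. We do not determine the large sieve constant of the standard coefficients for longer sums.
\end{rk}

\subsubsection{Moments of $L$-functions}

\begin{thm}[Lindelöf on average]\label{thm:mom}
For all $1\le T_1\le T_2$ and $T\ge1$,
\[
\sum_{\varpi\in\cF(T_1,T_2)}|L(\tfrac12,\varpi,\Spin)|^4\ll_\eps T_1^2T_2^{4+\eps},\qquad
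\sum_{\varpi\in\cF(T,T)}|L(\tfrac12,\varpi,\Std)|^2\ll_\eps T^{6+\eps}.
\]
\end{thm}

\begin{rk}
When $T_1\asymp T_2\asymp T$, the bounds in \cite[Theorems~1.4 and~1.5]{clm} are $T^{35/4+\eps}$ for the second spinor moment and, under a functoriality hypothesis, $T^{39/4+\eps}$ for the second standard moment.
\end{rk}

\subsection{Structure of the paper}

Section~\ref{sec:forms} lists the known results that we use. In Section~\ref{sec:poincare} we construct the Poincaré series and describe it in terms of lattices. Sections~\ref{sec:spec} and~\ref{sec:arith} prove the two technical results, and Section~\ref{sec:cons} deduces the theorems above.

The value of $\eps>0$ may change from line to line. We write $e(x)=e^{2\pi ix}$, and $\EE$ denotes the average over a finite set.

\section{Automorphic forms on GSp(4)}\label{sec:forms}

\subsection{The symplectic group}

We follow the conventions of \cite{clm}. Let $G=\Sp(4,\R)$ be the group of the form
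\[
\langle v,v'\rangle=v_1v_3'+v_2v_4'-v_3v_1'-v_4v_2'
\]
on column vectors, and let $\Gamma=\Sp(4,\Z)$. Let $U$ be the group of matrices
\[
u=\begin{pmatrix}1&x_1&x_2&x_3\\&1&x_4&x_5\\&&1\\&&-x_1&1\end{pmatrix},\qquad x_3=x_4+x_1x_5,
\]
with measure $du=dx_1dx_2dx_4dx_5$, and let $\bar U$ be its transpose. For $M=(k,m)\in\N^2$ put $\psi_M(u)=e(kx_1+mx_5)$, and put $\psi=\psi_{(1,1)}$. For $y\in\R_+^2$ set
\[
\iota(y)=\diag\big(y_1y_2^{1/2},\,y_2^{1/2},\,y_1^{-1}y_2^{-1/2},\,y_2^{-1/2}\big),\qquad y^\eta=y_1^2y_2^{3/2}.
\]
In the coordinates $g=u\iota(y)\bar u$ we take the Haar measure $y^{-2\eta}du\,\frac{dy_1dy_2}{y_1y_2}\,d\bar u$.

\subsection{Fourier coefficients}

A Hecke--Maaß cusp form $\varpi$ is the spherical vector of an everywhere spherical, globally generic, cuspidal representation of $\mathrm{PGSp}(4)$ over $\mathbf Q$. We view it as a function on $\Gamma\backslash G$. Genericity is no restriction by \cite[Proposition~2.1]{clm}. These representations occur with multiplicity one \cite{js}, and distinct forms generate orthogonal subspaces of $L^2(\Gamma\backslash G)$.

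For $\varpi\in\cF$ with parameter $\mu$, put
\[
i\nu_1=-\mu_1-\mu_2,\qquad i\nu_2=-\mu_1,\qquad p_1=-2+i\nu_1,\qquad p_2=-\tfrac32+i\nu_2 .
\]
Thus $|\nu_1|\le2T_2$ and $|\nu_2|\le T_1$. Let $\mathcal I_\mu$ be the space of smooth functions $\phi$ on $G$ which are left invariant under $\bar U$ and under diagonal sign matrices, and satisfy $\phi(\iota(y)g)=y_1^{p_1}y_2^{p_2}\phi(g)$. Under right translation, and with the norm of $L^2(U)$, this is the irreducible unitary representation generated by $\varpi$. It contains $C_c^\infty(U)$. The Jacquet integral
\[
W_\phi(g)=\int_U\phi(ug)\overline{\psi(u)}\,du
\]
is defined by analytic continuation in general. We shall only evaluate it when the integrand has compact support.

There is an equivariant map $\phi\mapsto\varpi_\phi$ from $\mathcal I_\mu$ to the cusp forms such that
\begin{equation}\label{eq:fourier}
\int_{U(\Z)\backslash U}\varpi_\phi(ug)\overline{\psi_M(u)}\,du=A_\varpi(M)M^{-\eta}W_\phi(\iota(M)g),\qquad A_\varpi(1,1)=1.
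\end{equation}
The spherical vector with $\phi(1)=1$ gives the arithmetically normalised form of \cite{clm}, up to a factor of constant modulus. By Chen and Ichino \cite[Theorem~1.1]{ci}, its square norm is $\asymp L(1,\varpi,\mathrm{Ad})$. This is $\ll T_2^\eps$ by Li \cite{li}; see \cite[Lemma~2.2]{clm}. By irreducibility,
\begin{equation}\label{eq:norm}
\|\varpi_\phi\|^2\ll T_2^\eps\|\phi\|^2\qquad(\phi\in\mathcal I_\mu).
\end{equation}

By the Casselman--Shalika formula, $A_\varpi$ is multiplicative, and $A_\varpi(p^a,p^b)$ is the character of $\Sp(4,\C)$ of highest weight $(a+b,a)$ at the Satake parameter. These numbers are real. We use the standard identities
\begin{gather}
L(s,\varpi,\Spin)=\sum_m\frac{A_\varpi(1,m)}{m^s},\qquad L(s,\varpi,\Std)=\zeta(2s)\sum_k\frac{A_\varpi(k,1)}{k^s},\label{eq:L1}\\
L(s,\varpi,\Spin)^2=\zeta(2s)\sum_{k,m}\frac{\tau(m)A_\varpi(k,m)}{(k^2m)^s},\label{eq:L2}
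\end{gather}
of which the last is Littlewood's identity for symplectic characters. We also use the generating series (see \cite[\S2.2.4]{clm})
\begin{multline}\label{eq:gen}
\sum_{k,m}\frac{A_\varpi(k,m)}{k^sm^w}=L(s,\varpi,\Std)L(w,\varpi,\Spin)\\
\times\prod_p(1-p^{-s})\Big((1+p^{-s})(1+p^{-s-2w})-A_\varpi(1,p)p^{-s-w}\Big).
\end{multline}

\subsection{$L$-functions}\label{ss:L}

By \cite[Theorem~12.1]{gt}, each $\varpi$ has a self-dual transfer $\Pi$ to $\GL(4)$, compatible with the local parameters at all places. We have $L(s,\Pi)=L(s,\varpi,\Spin)$, and $\Pi$ determines $\varpi$. Either $\Pi$ is cuspidal, or $\Pi=\sigma\boxplus\sigma'$ for distinct cuspidal representations $\sigma,\sigma'$ of $\mathrm{PGL}(2)$. Every such sum is the transfer of a generic cuspidal representation, called a Yoshida lift. The component $\Pi_\infty$ is induced from the four characters $\mathrm{sgn}^a|\cdot|^{\pm\mu_j}$ with a common $a\in\{0,1\}$, which we call the parity of $\varpi$.

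By Kim \cite{kim}, and Ramakrishnan \cite{ram} for Yoshida lifts, $\wedge^2\Pi$ is an isobaric sum of unitary cuspidal representations. We have $L(s,\wedge^2\Pi)=\zeta(s)L(s,\varpi,\Std)$. The completed standard $L$-function has the usual functional equation, and at most simple poles at $0$ and $1$.

Let $\Xi$ be $\Pi$ or $\wedge^2\Pi$, for $\varpi\in\cF$. Li's theorem \cite[Theorem~2]{li} gives $L(1+\eps,\Xi\times\widetilde\Xi)\ll_\eps T_2^\eps$. By Cauchy's identity for Schur functions and Cauchy--Schwarz, the Dirichlet coefficients satisfy
\begin{equation}\label{eq:li}
\sum_n\frac{|\lambda_\Pi(n)|^2+|\lambda_{\wedge^2\Pi}(n)|^2+|\lambda_{\Pi\times\Pi'}(n)|}{n^{1+\eps}}\ll T_2^\eps\qquad(\varpi,\varpi'\in\cF).
\end{equation}

\begin{lem}\label{lem:hecke}
For $\varpi\in\cF$ there are numbers $c_\varpi(k,d)$ such that, for all $k,m$ and $X\ge1$,
\[
A_\varpi(k,m)=\sum_{d\mid(k^2,m)}c_\varpi(k,d)A_\varpi(1,m/d),\qquad\sum_{k\le X}\frac1k\sum_{d\mid k^2}|c_\varpi(k,d)|^2\ll(XT_2)^\eps .
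\]
\end{lem}

\begin{proof}
Let $c_\varpi(k,d)$ be the coefficients of \eqref{eq:gen} divided by $L(w,\varpi,\Spin)$. They vanish unless $d\mid k^2$, and
\[
c_\varpi(k,d)\ll k^\eps\sum_{tt'\mid k}|\lambda_{\wedge^2\Pi}(t)\lambda_\Pi(t')|.
\]
Now apply Cauchy--Schwarz, the divisor bound and \eqref{eq:li}.
\end{proof}

\section{Poincaré series and symplectic lattices}\label{sec:poincare}

\subsection{The Poincaré series}

Put $Q=T_1T_2$. In terms of elementary matrices, the Lie algebra of $\bar U$ has the basis
\[
X_1=E_{21}-E_{34},\qquad X_2=E_{42},\qquad X_3=E_{41}+E_{32},\qquad X_4=E_{31}.
\]
Let $(B_1,B_2,B_3,B_4)=(T_2^2,T_1^2,Q^2,Q^2)$ and
\[
\Omega=\{\exp(t_1X_1)\cdots\exp(t_4X_4):|t_i|\le\kappa/B_i\},
\]
where $\kappa>0$ is a small absolute constant chosen in Section~\ref{sec:spec}. Fix a nonzero real function $\omega\in C_c^\infty((1,2))$. Define
\[
F(u\iota(y)\bar u)=\psi(u)\,y^\eta\omega(y_1)\omega(y_2)\mathbf 1_\Omega(\bar u),
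\]
and $F=0$ elsewhere on $G$. Its norm on $U\backslash G$ satisfies $\|F\|^2\asymp\vol\Omega\asymp Q^{-6}$.

Let $\alpha$ be supported on $N/2<k^2m\le N$, and put
\[
f_0(g)=\sum_M\overline{\alpha(M)}M^{-\eta}F(\iota(M)g),\qquad P(g)=\sum_{\gamma\in U(\Z)\backslash\Gamma}f_0(\gamma g).
\]
The function $P$ is bounded and has compact support in $\Gamma\backslash G$. Unfolding, \eqref{eq:fourier} and orthogonality of characters give
\begin{equation}\label{eq:unfold}
\langle\varpi_\phi,P\rangle=\langle W_\phi,F\rangle\sum_M\alpha(M)A_\varpi(M),\qquad\int_{U(\Z)\backslash G}|f_0|^2=\|\alpha\|_2^2\|F\|^2 .
\end{equation}

\subsection{Functions of lattices}

We identify $\Gamma\backslash G$ with the space of self-dual lattices $\cL$ in the symplectic space $\R^4$. Pairs $(\cL,v)$, with $v$ in the set $\cL_\prim$ of primitive vectors, carry the measure $\int\sum_v\cdots\,d\cL$.

Write $v^\flat=(v_1,v_3)$ and $v^\sharp=(v_2,v_4)$. If $v_1\ne0$ and $w\in v^\perp$, put
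\[
s_v(w)=w_1/v_1,\qquad\pi_v(w)=w^\sharp-s_v(w)v^\sharp .
\]
Then $(s_v,\pi_v)$ is an isomorphism $v^\perp\to\R\times\R^2$, and $\langle w,w'\rangle=\det(\pi_vw,\pi_vw')$. To $(\cL,v)$ we attach
\[
\Lambda=\pi_v(\cL\cap v^\perp),\qquad x\in\widehat\Lambda=\operatorname{Hom}(\Lambda,\R/\Z),\quad x(\pi_vw)=s_v(w)\bmod1 .
\]
The lattice $\Lambda\subset\R^2$ has covolume one. The unipotent radical of the stabiliser of $v$ fixes $\Lambda$ and acts on $x$ through all translations. So, for given $(v,\Lambda)$, the point $x$ is distributed according to the Haar probability measure of $\widehat\Lambda$.

For a vector $w$ in $\R^4$, or in $\R^2$ with the determinant form, let $n_w(t)$ be the transvection $z\mapsto z+t\langle w,z\rangle w$. Given $R>0$ and $T\ge1$, set
\[
\cB=\{v\in\R^4:\ R/K_0\le v_1\le K_0R,\ |v_3|\le K_0R,\ |v^\sharp|\le K_0R/T\},
\]
where $K_0$ is a fixed large constant. We call a bounded, measurable, compactly supported function $f(\cL,v)$ \emph{admissible} if it has the form
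\begin{equation}\label{eq:adm}
f(\cL,v)=\sum_{0\ne\xi\in\Lambda}b(v,\Lambda,\xi)\,e(x(\xi)),
\end{equation}
where
\begin{enumerate}
\item[(i)] $f$ and $b$ vanish unless $v\in\cB$, and $b$ vanishes unless $RT/K_0\le|\xi|\le K_0RT$;
\item[(ii)] each periodic function $t\mapsto b(v,n_\xi(t)\Lambda,\xi)$ has mean zero.
\end{enumerate}
We call $f$ \emph{primitive} if moreover $b$ is supported on primitive $\xi$. We write
\[
P_f(\cL)=\sum_{v\in\cL_\prim}f(\cL,v).
\]

\begin{prop}\label{prop:dict}
Let $R=N^{1/2}/Q$ and $T=T_2$. There is an admissible $f$ with $\|P_f\|=\|P\|$ and $\|f\|=\|\alpha\|_2\|F\|$. It is primitive if $\alpha$ is supported on $k=1$.
\end{prop}

\begin{proof}
Let $\mathbf a=\diag(Q,T_1,Q^{-1},T_1^{-1})$, and let $\mathbf e_i$ be the standard basis. To $g\in G$ attach
\[
\cL=(g\mathbf a)^{-1}\Z^4,\qquad v=(g\mathbf a)^{-1}\mathbf e_1,\qquad w=(g\mathbf a)^{-1}\mathbf e_2 .
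\]
This identifies $U(\Z)\backslash G$ with the pairs $(\cL,v)$ equipped with a primitive class $w\in(\cL\cap v^\perp)/\Z v$. Let $f(\cL,v)$ be the sum of $f_0$ over these classes. Then $P=P_f$.

Let $g=u\iota(y)\bar u$ with $\bar u\in\Omega$. A direct computation gives
\[
v=y_1^{-1}y_2^{-1/2}\mathbf a^{-1}(1,-t_1,t_1t_3-t_4,t_1t_2-t_3)^\top,\qquad
w=y_2^{-1/2}\mathbf a^{-1}(0,1,-t_3,-t_2)^\top-x_1v .
\]
The term $M=(k,m)$ of $f_0$ is supported on $y_1\asymp1/k$, $y_2\asymp1/m$. There $v\in\cB$, and the vector $\xi=-k\pi_v(w)$ satisfies
\[
|\xi|\asymp km^{1/2}/T_1\asymp RT,\qquad x(\xi)=kx_1 .
\]
So the terms of $f_0$ with a given $k$ add up to $e(x(\xi))$ times
\[
\sum_m\overline{\alpha(M)}M^{-\eta}e(mx_5)F(\iota(M)\iota(y)\bar u).
\]
This factor is a function of $(v,\Lambda,\xi)$. Indeed, these data determine $k$, then $(v,\pi_vw)$ determines $(y,\bar u)$, and $\Lambda$ determines $x_5$ modulo~$1$. Varying $x_5$ moves $\Lambda$ by the transvections $n_\xi(t)$, so (ii) holds because $m\ne0$. Each nonzero $\xi\in\Lambda$ arises from exactly one pair $(k,w)$. This proves \eqref{eq:adm}, and Parseval's identity gives $\|f\|=\|f_0\|$.
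\end{proof}

\section{Properties of the spectral transform}\label{sec:spec}

\begin{thm}[Spectral lower bound]\label{thm:spec}
If $\kappa$ is small enough, then for each $\varpi\in\cF$ there is a nonzero $\phi\in\mathcal I_\mu$ such that
\[
|\langle W_\phi,F\rangle|^2\gg T_1^{-2}T_2^{-4}\|\phi\|^2\|F\|^2 .
\]
\end{thm}

\begin{proof}
\emph{Step 1: choice of the vector.} For $\phi\in C_c^\infty(U)$, a change of variables gives
\[
W_\phi(\iota(y))=y^\eta y_1^{i\nu_1}y_2^{i\nu_2}\int_U\phi(u)e(-y_1x_1-y_2x_5)\,du .
\]
Put $\Phi_j(x)=\int_0^\infty\omega(y)y^{-i\nu_j}e(xy)\,dy/y$. Then
\begin{equation}\label{eq:Theta}
\int W_\phi(\iota(y))\,y^{-\eta}\omega(y_1)\omega(y_2)\frac{dy_1dy_2}{y_1y_2}=\Theta(\phi):=\int_U\phi(u)\overline{\Phi_1(x_1)\Phi_2(x_5)}\,du .
\end{equation}
Plancherel's formula and integration by parts give
\begin{equation}\label{eq:Phi}
\|\Phi_j\|_2\asymp1,\qquad\|\Phi_j'\|_2+\|x\Phi_j'-i\nu_j\Phi_j\|_2\ll1,\qquad\|x\Phi_j\|_2\ll1+|\nu_j| .
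\end{equation}
Fix a smooth $\beta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
\[
(Z_1,Z_2,Z_4,Z_5)=(KT_2,\,Q^2,\,T_1^2,\,KT_1),\qquad\phi(u)=\Phi_1(x_1)\Phi_2(x_5)\prod_j\beta(x_j/Z_j).
\]
By the last bound in \eqref{eq:Phi}, we may fix an absolute constant $K$ such that
\[
\Theta(\phi)\asymp\|\phi\|^2\asymp Z_2Z_4=T_1^4T_2^2 .
\]
With $\partial_j=\partial/\partial x_j$ and $D=x_1\partial_1-p_1$, we also obtain from \eqref{eq:Phi} that
\begin{equation}\label{eq:der}
\|\partial_1\phi\|+\|D\phi\|+\|\partial_5\phi\|+Q^2\|\partial_2\phi\|+T_1^2\|\partial_4\phi\|\ll\|\phi\| .
\end{equation}

\emph{Step 2: approximate invariance.} Row reduction of the first two rows of $u(1+tX_i)$ shows that the $X_i$ act on $C_c^\infty(U)\subset\mathcal I_\mu$ by
\begin{align*}
X_1&=2(p_1-p_2)x_1-x_1^2\partial_1-x_1x_2\partial_2+(x_1x_4-x_2)\partial_4-2x_4\partial_5,\\
X_2&=x_5D+2p_2x_5+x_4\partial_1-x_4x_5\partial_4-x_5^2\partial_5,\\
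X_3&=2p_2x_4+2(p_1-p_2)x_1x_5+(x_2-x_1x_3)\partial_1-x_2x_3\partial_2\\
&\qquad+(x_1x_4x_5-x_2x_5-x_4^2)\partial_4-2x_4x_5\partial_5,\\
X_4&=-x_2D+(p_1-2p_2)x_1x_4-x_2^2\partial_2+(x_1x_4-x_2)x_4\partial_4-x_4^2\partial_5 .
\end{align*}
We have $p_1\ll T_2$ and $p_2\ll T_1$. On the box $|x_j|\le3Z_j$ we also have $x_3\ll Q$. Estimating each term by \eqref{eq:der} gives $\|X_i\phi\|\ll B_i\|\phi\|$. By unitarity, the right translates of $\phi$ satisfy
\[
\|\bar u\cdot\phi-\phi\|\le\sum_i|t_i|\,\|X_i\phi\|\ll\kappa\|\phi\|\qquad(\bar u\in\Omega).
\]
On the same box, the coefficient of $\partial_j$ in $X_i$ is $O(B_iZ_j)$. The flow of $X_i$ for time $|t_i|\le\kappa/B_i$ thus moves $x_j$ by $O(\kappa Z_j)$. So for small $\kappa$ each $\bar u\cdot\phi$ is supported in that box. Cauchy--Schwarz now gives
\[
\Theta(\bar u\cdot\phi)=(1+O(\kappa))\,\Theta(\phi)\qquad(\bar u\in\Omega).
\]

\emph{Step 3: conclusion.} By \eqref{eq:Theta}, $\langle W_\phi,F\rangle=\int_\Omega\Theta(\bar u\cdot\phi)\,d\bar u$. Hence, for small $\kappa$,
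\[
\frac{|\langle W_\phi,F\rangle|^2}{\|\phi\|^2\|F\|^2}\asymp T_1^4T_2^2\vol\Omega\asymp T_1^{-2}T_2^{-4}.\qedhere
\]
\end{proof}

\section{Properties of the arithmetic side}\label{sec:arith}

\subsection{Statement of the result}

\begin{thm}[Norm of the Poincaré series]\label{thm:arith}
Let $f$ be admissible with parameters $R>0$ and $T\ge1$.
\begin{enumerate}
\item[(A)] We have $\|P_f\|^2\ll(1+R^2)(1+R^2/T^2)\|f\|^2$.
\item[(B)] If $f$ is primitive and $R\le T^2$, then $\|P_f\|^2\ll T^\eps(1+R^2)\|f\|^2$.
\end{enumerate}
\end{thm}

The \emph{slope} of $v\in\cB$ is the bounded number $\theta(v)=v_3/v_1$. For $v,v'\in\cB$,
\begin{equation}\label{eq:slope}
\langle v,v'\rangle=v_1v_1'\big(\theta(v')-\theta(v)\big)+O(R^2/T^2).
\end{equation}
For an interval $I$, let $\cB_I=\{v\in\cB:\theta(v)\in I\}$. The restriction $f_I$ of $f$ to $v\in\cB_I$ is again admissible, and we put $P_I=P_{f_I}$. For a subspace $E\subset\R^4$, put
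\[
P_{I,E}(\cL)=\sum_{v\in\cL_\prim\cap E}f_I(\cL,v).
\]

We use two facts from the geometry of numbers.
\begin{enumerate}
\item[(G1)] If the points of a lattice in a symmetric convex body span the space, then their number is $O(\text{volume}/\text{covolume})$. This is Blichfeldt's inequality.
\item[(G2)] A set of vectors in a planar lattice of covolume one, with all pairwise determinants bounded by $\Delta$, lies on $O(1+\Delta)$ lines through the origin.
\end{enumerate}
For (G2), take a pair $\xi,\xi'$ of maximal determinant. If it is nonzero, apply (G1) to the parallelogram $\{a\xi+b\xi':|a|,|b|\le1\}$, which contains the set.

\subsection{Orthogonality in Lagrangian planes}

In sums over $E$, the plane $E$ is Lagrangian and spanned by vectors of $\cL$.

\begin{lem}\label{lem:lag}
If $f$ is admissible and $\mathsf m\ge0$ is a measurable function of the lattice $\cL\cap E$, then
\[
\int\sum_E\mathsf m(\cL\cap E)|P_{I,E}(\cL)|^2d\cL\le2\int\sum_E\mathsf m(\cL\cap E)\sum_{v\in\cL_\prim\cap E}|f_I(\cL,v)|^2d\cL .
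\]
\end{lem}

\begin{proof}
Let $U_E\cong\R^3$ be the group generated by the $n_w(t)$ with $w\in E$. It fixes $E$ pointwise, and the orbit $U_E\cL$ is a compact torus. Averaging over these tori preserves the measure on pairs $(\cL,E)$. It thus suffices to prove the inequality on one torus, with $\mathsf m=1$.

The characters of $U_E$ correspond to the quadratic forms $\mathsf q$ on $E$, through $n_w(t)\mapsto e(t\mathsf q(w))$. Fix $v\in\cL_\prim\cap E\cap\cB_I$ and consider $n\mapsto f_I(n\cL,v)$. It is invariant under $n_v(t)$, which acts trivially on $v^\perp$. So its Fourier expansion only involves forms with $\mathsf q(v)=0$.

We claim that $\mathsf q=0$ does not occur. Choose $w\in E\setminus\R v$. The maps
\[
z\mapsto z+t\langle w,z\rangle v+t\langle v,z\rangle w
\]
belong to $U_E$. They fix $\Lambda$ and translate $x$ by $t\det(\pi_vw,\cdot)$. Averaging over them leaves only the terms of \eqref{eq:adm} with $\xi$ parallel to $\pi_vw$. For such $\xi$, the map $n_w(t)$ fixes $x(\xi)$ and replaces $\Lambda$ by $n_{\pi_vw}(t)\Lambda$. The claim follows from (ii).

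A nonzero binary quadratic form vanishes on at most two lines, and each line contains at most one element of $\cL_\prim\cap\cB$. So each character occurs for at most two vectors $v$. Parseval's identity finishes the proof.
\end{proof}

\begin{lem}\label{lem:near}
If $f$ is admissible and $I$ has length $\delta\ge T^{-2}$, then
\[
\|P_I\|^2\ll(1+\delta R^2)(1+R^2/T^2)\|f_I\|^2 .
\]
\end{lem}

\begin{proof}
Let $\mathcal S=\cL_\prim\cap\cB_I$. Call a Lagrangian plane \emph{rich} if it contains two elements of $\mathcal S$. If $v,v'\in\cB$ are orthogonal, then $|\pi_vv'|\ll R/T$. So by (G2), each $v\in\mathcal S$ lies in $O(1+R^2/T^2)$ rich planes. We claim that
\begin{equation}\label{eq:pointwise}
|P_I(\cL)|^2\ll(1+\delta R^2)\Big(\sum_{E\text{ rich}}|P_{I,E}(\cL)|^2+(1+R^2/T^2)\sum_v|f_I(\cL,v)|^2\Big).
\end{equation}
If $\mathcal S$ spans $\R^4$, then $|\mathcal S|\ll\delta R^4/T^2$ by (G1), and \eqref{eq:pointwise} follows from Cauchy--Schwarz.

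Otherwise $\mathcal S\subset w^\perp$ for some $w\in\cL_\prim$, with $w_1\ge0$ say. Let $E_1,\dots,E_r$ be the distinct planes spanned by $w$ and an element of $\mathcal S\setminus\{w\}$. The lattice $(\cL\cap w^\perp)/\Z w$ is unimodular, so $r\ll1+\delta R^2$ by \eqref{eq:slope} and (G2). We have
\[
P_I(\cL)=\sum_{i\le r}P_{I,E_i}(\cL)-(r-1)f_I(\cL,w).
\]
The last term vanishes unless $w\in\mathcal S$, and then we also have $r\ll1+R^2/T^2$. If $E_i$ is not rich, then $P_{I,E_i}$ has a single term. Cauchy--Schwarz again gives \eqref{eq:pointwise}.

Richness depends only on $\cL\cap E$. We may therefore integrate \eqref{eq:pointwise} and apply Lemma~\ref{lem:lag}.
\end{proof}

Statement (A) is the case where $I$ contains all slopes. For (B) we need two more lemmas.

\subsection{A finite Radon transform}

For $d\mid c$, let $J(c,d)$ be the group of $j\in(\Z/c)^\times$ with $j\equiv1\pmod d$. Its order is $\gg c^{1-\eps}/d$. For a function $\Psi$ on the primitive vectors of $(\Z/c)^2$, put
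\[
D_d\Psi(\lambda)=\EE_{j\in J(c,d)}\Psi(j\lambda),\qquad\|\Psi\|^2=\EE_{\lambda\text{ primitive}}|\Psi(\lambda)|^2 .
\]

\begin{lem}\label{lem:radon}
Let $\lambda_0,\lambda_0'\in(\Z/c)^2$ be primitive, with determinant $n$, and let $h=(n,c)$. Then
\[
\Big|\EE_{\sigma\in\SL(2,\Z/c)}\Psi(\sigma\lambda_0)\overline{\Psi'(\sigma\lambda_0')}\Big|\ll c^\eps\sum_{d\mid c}\min\Big(1,\frac{h^{3/2}}{d^{1/2}}\Big)\big(\|D_d\Psi\|^2+\|D_d\Psi'\|^2\big).
\]
\end{lem}

\begin{proof}
Denote the average by $\mathcal R(\Psi,\Psi')$. Extend the functions by zero to $(\Z/c)^2$, and let $\|\cdot\|_*^2$ be the mean square over this whole group. Primitive vectors have density at least $1/\zeta(2)$, so $\|\cdot\|\ll\|\cdot\|_*$.

Write $\Psi=\sum_{d\mid c}\Psi_d$, where $\Psi_d$ collects the additive characters of exact order $d$. The operator $D_d$ respects this decomposition and fixes $\Psi_d$, so $\|\Psi_d\|_*\le\|D_d\Psi\|$. By symmetry and the divisor bound, it suffices to show that
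\begin{equation}\label{eq:radon}
|\mathcal R(\Psi_{d'},\Psi'_d)|^2\ll c^\eps\min(1,h^3/d)\,\|\Psi_{d'}\|_*^2\|\Psi'_d\|_*^2\qquad(d,d'\mid c).
\end{equation}
The bound with $1$ is Cauchy--Schwarz.

For the other bound, assume $\lambda_0=(1,0)$ and $\lambda_0'=(z,n)$, and let $\lambda,\lambda^*$ be the columns of $\sigma$. Expand
\[
\Psi_d'(\sigma\lambda_0')=\sum_{\zeta\text{ of order }d}a(\zeta)\,e\big(\det(\zeta,z\lambda+n\lambda^*)/c\big).
\]
Averaging over the translates of $\lambda^*$ by multiples of $\lambda$ keeps only those $\zeta$ with $n\det(\zeta,\lambda)=0$. These are the $\zeta=t\lambda+r\lambda^*$ with $nr=0$, and their phase is $e((tn-rz)/c)$. There are $h$ values of $r$. Hence
\[
|\mathcal R(\Psi_{d'},\Psi_d')|^2\le h\|\Psi_{d'}\|^2\sum_{nr=0}\EE_\sigma\Big|\sum_{t\bmod c}a(t\lambda+r\lambda^*)e(tn/c)\Big|^2 .
\]
Substituting $(j^{-1}\lambda,j\lambda^*)$ for $(\lambda,\lambda^*)$ shows that the right side is unchanged if $e(tn/c)$ is replaced by $e(jtn/c)$, for any unit $j$. We average over $j$ and extend the sum to all $j\bmod c$ by positivity. For each $t$, the congruence $nt\equiv nt'\pmod c$ has $h$ solutions $t'$. So the right side is
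\[
\ll c^\eps h^2\|\Psi_{d'}\|^2\sum_\zeta|a(\zeta)|^2\,\EE_{\lambda\text{ primitive}}\mathbf 1_{\det(n\zeta,\lambda)=0}.
\]
Since $n\zeta$ has order at least $d/h$, the last average is $O(h/d)$. This proves \eqref{eq:radon}.
\end{proof}

\subsection{A large sieve on a two-dimensional torus}

Let $\Lambda\subset\R^2$ have covolume one. A linear form on $\R^2$ defines an element of $\widehat\Lambda$. Let $\mathcal X_c$ be the set of $\chi\in\widehat\Lambda$ such that $c\chi=0$ and $\ker\chi$ has no nonzero vector of length at most $1/8$.

\begin{lem}\label{lem:torus}
Let $1\le R\le T^2$, $1\le C\ll R^2$, $H\ge1$ and $\rho>0$. Let $S(x)=\sum_\xi b(\xi)e(x(\xi))$, where $\xi$ runs over primitive vectors of $\Lambda$ of length $O(RT)$. Put $\kappa_d=\min(1,Hd^{-1/2})$. Then
\begin{multline*}
\mathcal Q:=\sum_{c\le C}\sum_{d\mid c}\kappa_d\sum_{\chi\in\mathcal X_c}\int_{|x|\le\rho}\big|\EE_{j\in J(c,d)}S(x+j\chi)\big|^2dx\\
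\ll T^\eps\Big(C+\frac{C^2\rho}T+HTC^{3/2}\rho+HC^{5/2}\rho^2\Big)\sum_\xi|b(\xi)|^2,
\end{multline*}
where $x$ runs over linear forms on $\R^2$.
\end{lem}

\begin{proof}
Normalise $\sum|b(\xi)|^2=1$. Let $\xi_1,\xi_2$ be a reduced basis of $\Lambda$, and let $\ell=|\xi_1|$, so that $|\xi_2|\ll1/\ell$.

\emph{Case 1: $\ell\ge1/T$.} Extend the sum to all $\chi$ with $c\chi=0$. Majorise the disc by a nonnegative function of integral $O(\rho^2)$ whose Fourier transform is supported in the disc of radius $1/\rho$. Opening the square gives
\[
\mathcal Q\ll\rho^2\sum_{c\le C}\sum_{d\mid c}\kappa_dc^2\sum_{|\xi-\xi'|\le1/\rho}|b(\xi)|^2\,\EE_{j\in J(c,d)}\mathbf 1_{\xi'\equiv j\xi\bmod c\Lambda}.
\]
As $\xi$ is primitive, the last average is $O(c^\eps d/c)$. It vanishes unless $\xi'\equiv\xi\pmod{d\Lambda}$ and $c\mid\det(\xi,\xi')$. The terms $\xi'=\pm\xi$ therefore contribute $O(T^\eps HC^{5/2}\rho^2)$, whatever the size of $\ell$.

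For the other terms $\det(\xi,\xi')\ne0$, so there are $O(T^\eps)$ choices of $c$ once $\xi,\xi'$ are fixed. Given $\xi$ and $d$, there are $O((d\rho)^{-2}+(d\rho\ell)^{-1})$ choices of $\xi'\ne\xi$. These terms contribute
\[
\ll T^\eps\rho^2C\sum_{d\le C}\kappa_d\,d\Big(\frac1{d^2\rho^2}+\frac1{d\rho\ell}\Big)\ll T^\eps\big(C+HTC^{3/2}\rho\big).
\]

\emph{Case 2: $\ell<1/T$.} Use the coordinates $s=x(\xi_1)$ and $t=x(\xi_2)$, and write $S=\sum_lS_l(s)e(lt)$. Only $|l|\ll\ell RT\le T^2$ occur. The term $l=0$ involves only $\pm\xi_1$, so it is covered by the estimate for $\xi'=\pm\xi$ above. We may thus assume $S_0=0$.

The disc lies in the rectangle $|s|\le\rho\ell$, $|t|\le\rho'$, where $\rho'\asymp\rho/\ell$. Write $\chi=(a/c,a'/c)$. If $\chi\in\mathcal X_c$, then
\begin{equation}\label{eq:denom}
\text{the reduced denominator of $a/c$ exceeds $1/(8\ell)$.}
\end{equation}
We keep only this condition, which is stable under multiplying $a$ by units. Sum over all $a'$, and integrate over $t$ against a majorant as before. This forces $jl\equiv j'l'\pmod c$ and $|l-l'|\le1/\rho'$. We bound each product of two terms by the mean of their squares, and then replace $ja$ by $a$. The pair $(c,d)$ contributes
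\[
\ll\kappa_d\,c\rho'\sum_l\Big(\sum_{|l'-l|\le1/\rho'}\EE_{j\in J(c,d)}\mathbf 1_{l'\equiv jl\bmod c}\Big)\sum_{\substack{a\bmod c\\\eqref{eq:denom}}}\int_{|s|\le\rho\ell}|S_l(s+a/c)|^2ds .
\]
Put $r=(l,c/d)$. The congruence $l'\equiv jl\pmod c$ has at most $r$ solutions $j\in J(c,d)$, and none unless $l'\equiv l\pmod{dr}$. So the bracket is $\ll c^\eps(dr/c+1/(c\rho'))$. Moreover $\kappa_ddr\le Hc^{1/2}(l,c)^{1/2}$. Therefore
\[
\mathcal Q\ll T^\eps\sum_l\int_0^1|S_l(s)|^2\sum_{(c,a)}\big(1+H\rho'C^{1/2}(l,c)^{1/2}\big)\,ds,
\]
where $(c,a)\in\Z^2$ satisfies $1\le c\le C$, $|a-cs|\le C\rho\ell$ and \eqref{eq:denom}.

For any $h\ge1$, the number of these pairs with $h\mid c$ is $O(C\ell+C^2\rho\ell/h)$. Indeed, if they are all proportional, then \eqref{eq:denom} leaves at most $8C\ell$ of them, and otherwise (G1) applies. So the sum over $(c,a)$ is
\[
\ll C\ell+C^2\rho\ell+\frac{H\rho C^{1/2}}{\ell}\sum_{h\mid l}h^{1/2}\Big(C\ell+\frac{C^2\rho\ell}h\Big).
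\]
Since $\ell<1/T$ and $0<|l|\ll T^2$, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:arith} (B)}

By (A), we may assume that $1\le R\le T^2$ and that $T$ is large.

\subsubsection{Separating the slopes}

We use a Whitney decomposition, as in \cite{tvv}. Bisect repeatedly a fixed interval containing all slopes, down to a length $\delta_0\in[K_2T^{-2},2K_2T^{-2}]$, where $K_2$ is a large constant. Call two intervals of the same generation \emph{close} if they are equal or adjacent. Write $I\sim I'$ if they are not close but their parents are. Then
\[
\|P_f\|^2=\sum_{\substack{I,I'\text{ close}\\|I|=\delta_0}}\langle P_I,P_{I'}\rangle+\sum_{I\sim I'}\langle P_I,P_{I'}\rangle .
\]
By Lemma~\ref{lem:near}, the first sum is $\ll(1+R^2/T^2)^2\|f\|^2\ll R^2\|f\|^2$. There are $O(\log T)$ generations, and each $I$ has $O(1)$ partners. It remains to prove
\begin{equation}\label{eq:far}
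\langle P_I,P_{I'}\rangle\ll T^\eps R^2\big(\|f_I\|^2+\|f_{I'}\|^2\big)\qquad(I\sim I').
\end{equation}

Let $\delta=|I|$ and $\Delta=\delta R^2\ll R^2$. By \eqref{eq:slope}, $|\langle v,v'\rangle|\asymp\Delta$ for $v\in\cB_I$ and $v'\in\cB_{I'}$. For lattice vectors this is a nonzero integer, so we may assume $\Delta\gg1$.

If $w$ is orthogonal to both $v$ and $v'$, then $\det(w^\flat,v^\flat)$ and $\det(w^\flat,v'^\flat)$ are $O(|w^\sharp|R/T)$, while $|\det(v^\flat,v'^\flat)|\asymp\Delta$. Hence $w$ lies in the cone
\[
\mathcal C=\{w:|w^\flat|\le K_1|w^\sharp|/(\delta T)\},
\]
with $K_1$ independent of $K_2$. If $K_2$ is large enough, then for all $v\in\cB$ and $w\in\mathcal C\cap v^\perp$,
\begin{equation}\label{eq:cone}
\tfrac12|w^\sharp|\le|\pi_vw|\le2|w^\sharp|,\qquad|s_v(w)|\le\rho|\pi_vw|,\qquad\text{where }\rho\asymp\frac1{\delta RT}=\frac R{T\Delta}.
\end{equation}

The left side of \eqref{eq:far} is the integral of $f_I(\cL,v)\overline{f_{I'}(\cL,v')}$ over triples $(\cL,v,v')$. For such a triple put
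\[
\cL_1=\cL\cap(\R v+\R v'),\qquad\cL_0=\cL\cap\{v,v'\}^\perp .
\]
Call the triple \emph{degenerate} if $\cL_0$ contains a nonzero $w$ with $|w^\sharp|\le1/4$.

\subsubsection{Degenerate triples}

Let $\mathcal W=\{w\in\mathcal C:|w^\sharp|\le1/4\}$. By \eqref{eq:cone}, any $w\in\cL_\prim\cap v^\perp\cap\mathcal W$ has $0<|\pi_vw|\le1/2$. As $\Lambda$ has covolume one, $\pi_vw=q\xi_1$ for some integer $q$, where $\xi_1$ is a shortest vector of $\Lambda$. Since $\pi_v$ is injective on $\cL_0$, a degenerate triple has exactly two primitive vectors in $\cL_0\cap\mathcal W$. So these triples contribute
\begin{equation}\label{eq:degen}
\frac12\int\sum_{w\in\cL_\prim\cap\mathcal W}P_{I,w^\perp}(\cL)\overline{P_{I',w^\perp}(\cL)}\,d\cL .
\end{equation}
Here $P_{I,w^\perp}=\sum_{E\ni w}P_{I,E}$. By \eqref{eq:slope} and (G2), this sum has $O(\Delta)$ nonzero terms. Cauchy--Schwarz and Lemma~\ref{lem:lag}, with $\mathsf m=|\cL_\prim\cap E\cap\mathcal W|$, give
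\[
\int\sum_{w\in\cL_\prim\cap\mathcal W}|P_{I,w^\perp}|^2d\cL\ll\Delta\int\sum_v|f_I(\cL,v)|^2\,|\cL_\prim\cap v^\perp\cap\mathcal W|\,d\cL .
\]
For the vectors $w$ counted on the right, the points $(q,s_v(w))$ are primitive in a planar lattice of covolume one. They satisfy $|q|\le1/|\xi_1|$ and $|s_v(w)|\le\rho$. By (G2) there are $O(1+\rho/|\xi_1|)$ of them.

If $f_I(\cL,v)\ne0$, then $\Lambda$ has a primitive vector $\xi$ of length $\asymp RT$. Either $\xi=\pm\xi_1$ or $|\xi||\xi_1|\ge1$, and in both cases $1/|\xi_1|\ll RT$. The count is thus $O(1/\delta)$. Since $\Delta/\delta=R^2$, the expression \eqref{eq:degen} is $O(R^2\|f_I\|\|f_{I'}\|)$.

\subsubsection{Non-degenerate triples}

Because $\cL$ is self-dual, there is an integer $c\ge1$ such that the symplectic form on each of $\cL_0$ and $\cL_1$ is $c$ times a unimodular form. Moreover
\[
\cL=\{(w_1+w_0)/c:\ w_i\in\cL_i,\ w_0\equiv\mathsf g(w_1)\bmod c\cL_0\}
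\]
for a unique isomorphism $\mathsf g:\cL_1/c\cL_1\to\cL_0/c\cL_0$ which changes the sign of the unimodular forms. Conversely, every such $\mathsf g$ defines a self-dual lattice with the same $\cL_0$ and $\cL_1$. These gluing maps form a torsor under $\SL(2,\Z/c)$. With $n=[\cL_1:\Z v+\Z v']$ we have
\[
nc=|\langle v,v'\rangle|\asymp\Delta .
\]

The measure on triples is the Haar measure on a union of quotients of $G$ by discrete groups. The map $(\cL,v,v')\mapsto(\cL_0,\cL_1,v,v')$ is $G$-equivariant, and its fibres are these torsors. Degeneracy is constant on each fibre. We may therefore replace the integrand by its average over $\mathsf g$.

The vectors $\lambda=\mathsf g(v)$ and $\lambda'=\mathsf g(v')$ are primitive modulo $c$ and have determinant $\pm n$. We have
\[
\cL\cap v^\perp=\cL_0+\Z\,(v+\lambda)/c .
\]
So, within a fibre, $f_I(\cL,v)$ is a function $\Psi(\lambda)$ of $\lambda$ alone. Likewise $f_{I'}(\cL,v')=\Psi'(\lambda')$. This is the setting of Lemma~\ref{lem:radon}.

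We next compute $D_d\Psi$. Let $x_0$ be the linear form on $\R^2$ with $x_0(\pi_vw)=s_v(w)$ for $w\in\{v,v'\}^\perp$. By \eqref{eq:cone}, $|x_0|\le\rho$. We have
\[
\Lambda=\pi_v(\cL_0+\Z\lambda/c),\qquad x=x_0+\chi,
\]
where $\chi$ has kernel $\pi_v\cL_0$ and $\chi(\pi_v\lambda/c)=1/c$. Thus $\chi$ has order $c$, and $\chi\in\mathcal X_c$ by \eqref{eq:cone} and non-degeneracy. Multiplying $\lambda$ by a unit $j$ preserves $\Lambda$ and $x_0$, and multiplies $\chi$ by $j^{-1}$. Writing $S_{v,\Lambda}(x)$ for the sum in \eqref{eq:adm}, we obtain
\[
D_d\Psi(\lambda)=\EE_{j\in J(c,d)}S_{v,\Lambda}(x_0+j\chi).
\]
By Lemma~\ref{lem:radon}, the non-degenerate triples contribute $O(T^\eps(\Sigma+\Sigma'))$, where
\[
\Sigma=\int\sum_{\substack{v\in\cB_I,\ v'\in\cB_{I'}\\\text{non-degenerate}}}\ \sum_{d\mid c}\min\Big(1,\frac{(n,c)^{3/2}}{d^{1/2}}\Big)\big|\EE_{j\in J(c,d)}S_{v,\Lambda}(x_0+j\chi)\big|^2d\cL
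\]
and $\Sigma'$ is defined by exchanging the roles of $v$ and $v'$.

For $w\in v^\perp$ we have $\langle w,v'\rangle=\langle v,v'\rangle\big(s_v(w)-x_0(\pi_vw)\big)$. So, given $(\cL,v)$, the data $\langle v,v'\rangle=\pm nc$ and $x_0$ determine $v'$ modulo $\Z v$. This leaves $O(1)$ choices of $v'\in\cB$. We may thus bound the sum over $v'$ by a sum over $n$, over $c$, and over the forms $|x_0|\le\rho$ with $x-x_0\in\mathcal X_c$. Integration over $x\in\widehat\Lambda$ turns the last sum into $\sum_{\chi\in\mathcal X_c}\int_{|x_0|\le\rho}dx_0$.

Restrict $c$ to a dyadic range $C/2<c\le C$, where $1\le C\ll\Delta$. Then $n\le H^2$ for some $H\ge1$ with $H^2\asymp\Delta/C$, and
\[
\sum_{n\le H^2}\min\Big(1,\frac{(n,c)^{3/2}}{d^{1/2}}\Big)\le\tau(c)H^2\min(1,Hd^{-1/2}).
\]
Apply Lemma~\ref{lem:torus} for each $(v,\Lambda)$, and then Parseval's identity. This range contributes to $\Sigma$ at most $O(T^\eps\|f_I\|^2)$ times
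\begin{align*}
H^2\Big(C+\frac{C^2\rho}T+HTC^{3/2}\rho+HC^{5/2}\rho^2\Big)
&\ll\Delta+\frac{\Delta^2\rho}T+T\Delta^{3/2}\rho+\Delta^{5/2}\rho^2\\
&\ll\Delta+\frac{\Delta R}{T^2}+R\Delta^{1/2}+\frac{R^2\Delta^{1/2}}{T^2}.
\end{align*}
This is $O(R^2)$, because $\Delta\ll R^2$ and $R\le T^2$. The same argument bounds $\Sigma'$. This proves \eqref{eq:far} and Theorem~\ref{thm:arith}. \qed

\section{Consequences}\label{sec:cons}

\subsection{The large sieve for short sums}\label{ss:short}

By a dyadic decomposition, assume that $\alpha$ is supported on $N/2<k^2m\le N$. For each $\varpi\in\cF$ choose $\phi$ as in Theorem~\ref{thm:spec}. The forms $\varpi_\phi$ are pairwise orthogonal. Bessel's inequality, \eqref{eq:norm} and \eqref{eq:unfold} give
\[
\sum_{\varpi\in\cF}\Big|\sum_M\alpha(M)A_\varpi(M)\Big|^2\ll T_1^2T_2^{4+\eps}\,\frac{\|P\|^2}{\|F\|^2}.
\]
Now use Proposition~\ref{prop:dict}, in which $R^2=N/(T_1T_2)^2$. Theorem~\ref{thm:arith}~(A) gives Theorem~\ref{thm:two}. Theorem~\ref{thm:arith}~(B) gives Theorem~\ref{thm:main} in the range
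\[
N\le N_0:=T_1^2T_2^6 .
\]
Replacing $T_2$ by $T_2N_0^\eps$ enlarges the family and extends this range to $N\le N_0^{1+\eps}$. The case $N=1$ shows that $|\cF|\ll T_1^2T_2^{4+\eps}$.

\subsection{The large sieve for long sums}

Let $N>N_0^{1+\eps}$. We may restrict $\cF$ to forms of one parity. For $z,z'\in\C^\cF$ put
\[
\mathbf A_n(z,z')=\sum_{\varpi,\varpi'}z_\varpi\overline{z'_{\varpi'}}\,\lambda_{\Pi\times\Pi'}(n).
\]
Cauchy's identity gives $\lambda_{\Pi\times\Pi'}(p^j)=\sum_\varkappa s_\varkappa(\Pi_p)s_\varkappa(\Pi_p')$, where $\varkappa$ runs over the partitions of $j$ into at most four parts. The values of the Schur functions $s_\varkappa$ are real, so $\mathbf A_n$ is positive semidefinite. The partition with one part gives $A_\varpi(1,p^j)$.

On $\Sp(4,\C)$, each $s_\varkappa$ is a sum of at most $(j+1)^6$ irreducible characters. Their highest weights $(a+b,a)$ occur in $(\C^4)^{\otimes j}$, so $j-2a-b$ is even and nonnegative. Hence
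\begin{equation}\label{eq:psd}
\Big|\sum_\varpi z_\varpi A_\varpi(1,n)\Big|^2\le\mathbf A_n(z,z)\ll n^\eps\sum_{r^2k^2m=n}\Big|\sum_\varpi z_\varpi A_\varpi(k,m)\Big|^2 .
\end{equation}

\subsubsection{The dual sum}

By \eqref{eq:psd} and Lemma~\ref{lem:hecke},
\[
\sum_{n\le N_0}\frac{\mathbf A_n(z,z)}{n^{1/2}}\ll T_2^\eps\sum_{k\le N_0}\frac1k\sum_{d\mid k^2}\sum_{m\le N_0}\frac1{m^{1/2}}\Big|\sum_\varpi z_\varpi c_\varpi(k,d)A_\varpi(1,m)\Big|^2 .
\]
To the sum over $m$ we apply the dual form of the result of Section~\ref{ss:short}, in dyadic ranges. Note that $T_1^2T_2^4\le T_2^2N_0^{1/2}$. Using Lemma~\ref{lem:hecke} again, and Cauchy--Schwarz for $\mathbf A_n$, we obtain
\begin{equation}\label{eq:dual}
\sum_{n\le N_0}\frac{|\mathbf A_n(z,z')|}{n^{1/2}}\ll T_2^{2+\eps}N_0^{1/2}\|z\|_2\|z'\|_2 .
\end{equation}

\subsubsection{The functional equation}

Fix a nonnegative $V\in C_c^\infty(\R_+)$ with $V\ge1$ on $[1/2,1]$, and let $\widetilde V$ be its Mellin transform. By duality and \eqref{eq:psd}, Theorem~\ref{thm:main} will follow from
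\begin{equation}\label{eq:goal}
\sum_nV(n/N)\mathbf A_n(z,z)\ll T_2^2N^{1+\eps}\|z\|_2^2 .
\end{equation}
Write $\mu_j=i\tau_j$ and $\mu_j'=i\tau_j'$. The forms have level one and equal parity, so Rankin--Selberg theory gives $L(s,\Pi\times\Pi')=\gamma(s)L(1-s,\Pi\times\Pi')$, where
\[
\gamma(s)=\prod_{a,b\in\{1,2\}}\prod_{\pm,\pm}\frac{\Gamma_\R(1-s\pm i\tau_a\pm i\tau_b')}{\Gamma_\R(s\pm i\tau_a\pm i\tau_b')},\qquad\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2).
\]
The function $\gamma$ is holomorphic for $\Re s<1$. Four of the sixteen shifts are $O(T_1)$, and the others are $O(T_2)$. So on $\Re s=-A<0$ we have
\begin{equation}\label{eq:gamma}
\gamma(s)\ll_AN_0^{1+2A}(1+|s|)^{16A+8}.
\end{equation}
Mellin inversion and a shift of contour give
\begin{multline*}
\sum_nV(n/N)\lambda_{\Pi\times\Pi'}(n)=\operatorname*{Res}_{s=1}\widetilde V(s)N^sL(s,\Pi\times\Pi')\\
+\frac1{2\pi i}\int_{(-1)}\widetilde V(s)N^s\gamma(s)\sum_n\frac{\lambda_{\Pi\times\Pi'}(n)}{n^{1-s}}\,ds .
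\end{multline*}

The residue vanishes unless $\Pi$ and $\Pi'$ share a cuspidal constituent. For a given $\varpi$ this leaves $O(T_2^2)$ forms $\varpi'$, by the Weyl law for $\SL(2,\Z)$. By \eqref{eq:li}, the functional equation and the Phragmén--Lindelöf principle, $L(s,\Pi\times\Pi')\ll T_2^{O(\eps)}$ on the circle $|s-1|=\eps$. So each residue is $O(N^{1+\eps})$, and their total contribution is acceptable for \eqref{eq:goal}.

For the terms $n>N_0$, move the contour to $\Re s=-A$. By \eqref{eq:li} and \eqref{eq:gamma}, they contribute $O_A(N_0^2(N_0/N)^A)$ for each pair $(\varpi,\varpi')$. This is negligible when $A$ is large in terms of $\eps$.

For the terms $n\le N_0$, move the contour to $s=\frac12+it$. There
\[
\gamma(\tfrac12+it)=\prod_{a,b}\prod_\pm g_t(\tau_a\pm\tau_b'),\qquad g_t(x)=e^{-2i\vartheta(t+x)-2i\vartheta(t-x)},
\]
where $\vartheta(x)=\arg\Gamma_\R(\frac12+ix)$. The function $\vartheta'$ is even, and $\vartheta''(x)\ll(1+|x|)^{-1}$. Hence $g_t'(x)\ll(1+|t|)^2/(1+|x|)$. Apply a smooth dyadic partition of unity, and the inequality $\|\widehat h\|_1^2\ll\|h\|_2\|h'\|_2$ to each piece. This gives
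\[
g_t(x)=\int_\R h_t(y)e(xy)\,dy\quad\text{for }|x|\le2T_2,\qquad\|h_t\|_1\ll(1+|t|)\log2T_2 .
\]
We insert this for each of the eight factors. The parameters of $\varpi$ and $\varpi'$ are then separated, and they only multiply the entries of $z$ by numbers of modulus one. By \eqref{eq:dual} and the rapid decay of $\widetilde V$, these terms contribute
\[
\ll N^{1/2}T_2^{2+\eps}N_0^{1/2}\|z\|_2^2\le T_2^{2+\eps}N\|z\|_2^2 .
\]
This proves \eqref{eq:goal}, and with it Theorem~\ref{thm:main}. \qed

\subsection{Optimality}

We prove Theorem~\ref{thm:lower}. The sequence supported at $n=1$ gives the lower bound $|\cF|$.

Fix distinct even Hecke--Maaß cusp forms $\sigma_1,\sigma_2$ for $\SL(2,\Z)$, and take $T_0$ large. Let $\mathcal G$ be the set of the other even forms with spectral parameter at most $T_2$, so that $|\mathcal G|\asymp T_2^2$. For $\sigma\in\mathcal G$ and $j=1,2$, consider the Yoshida lift with transfer $\sigma_j\boxplus\sigma$. Its local parameters are unramified at all places, including infinity. Their centralisers in $\Sp(4,\C)$ are connected, so each local packet consists of the spherical representation alone. Maaß forms of level one are tempered at infinity. The lift therefore gives a form $\varpi_{j,\sigma}\in\cF$, with
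\[
A_{\varpi_{j,\sigma}}(1,p)=\lambda_{\sigma_j}(p)+\lambda_\sigma(p).
\]
Let $z$ equal $(-1)^j$ on $\varpi_{j,\sigma}$ and $0$ elsewhere. By the prime number theorem for the Rankin--Selberg convolutions of the fixed forms $\sigma_1,\sigma_2$, we have for large $N$
\[
\sum_{p\le N}\Big|\sum_\varpi z_\varpi A_\varpi(1,p)\Big|^2=|\mathcal G|^2\sum_{p\le N}\big(\lambda_{\sigma_1}(p)-\lambda_{\sigma_2}(p)\big)^2\gg\frac{T_2^2N}{\log N}\|z\|_2^2 .
\]
Duality gives the second lower bound. For bounded $N$ it follows from $|\cF|\ge2|\mathcal G|$. \qed

\begin{rk}\label{rk:std}
Yoshida lifts also limit the large sieve for standard coefficients. Let $T_1=T_2=T$ be large and $2\le K\le T^{100}$. The lift of $\sigma\boxplus\sigma'$ has $A_\varpi(p,1)=1+\lambda_\sigma(p)\lambda_{\sigma'}(p)$. The sum of this over ordered pairs of distinct elements of $\mathcal G$ is at least
\[
|\mathcal G|(|\mathcal G|-1)-\sum_{\sigma\in\mathcal G}\lambda_\sigma(p)^2 .
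\]
Sum over $p\le K$, using $\sum_{p\le K}\lambda_\sigma(p)^2\ll KT^\eps$ \cite{li}, and apply Cauchy--Schwarz. With $\alpha$ the indicator function of the primes up to $K$, this shows that the large sieve constant is $\gg T^4K/\log K$. So the bound $T^{6+\eps}$ fails for $K\ge T^{2+2\eps}$.
\end{rk}

\subsection{Moments of $L$-functions}

We prove Theorem~\ref{thm:mom}. Let $\mathsf L(s)=\sum_nb_\varpi(n)n^{-s}$ be $L(s,\varpi,\Spin)^2$ or $L(s,\varpi,\Std)$. In the second case take $T_1=T_2=T$. The analytic conductor is $O(X^2)$, where $X=(T_1T_2)^2$ in the first case and $X=T^2$ in the second.

We use the approximate functional equation \cite[Theorem~5.3]{ik} with the auxiliary function $(1-4u^2)e^{u^2}$, which cancels the possible poles. Truncate the sum at $XT_2^\eps$, and then move the contour in the weight function to $\Re u=\eps$. Since $\varpi$ is tempered at infinity, Stirling's formula gives
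\[
|\mathsf L(\tfrac12)|^2\ll1+T_2^{O(\eps)}\int_\R e^{-t^2/2}\Big|\sum_{n\le XT_2^\eps}\frac{b_\varpi(n)}{n^{1/2+\eps+it}}\Big|^2dt .
\]
By \eqref{eq:L1} and \eqref{eq:L2}, the inner sum equals $\sum\alpha(k,m)A_\varpi(k,m)$, where $\alpha$ does not depend on $\varpi$ and $\|\alpha\|_2^2\ll T_2^\eps$. In the spinor case $\alpha$ is supported on $k^2m\le(T_1T_2)^2T_2^\eps$. In the standard case it is supported on $m=1$ and $k^2\le T^{4+2\eps}$. In both cases Theorem~\ref{thm:two} gives the bound $T_1^2T_2^{4+O(\eps)}$. \qed

\end{document}
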